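\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Heis}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Long-range order for the Heisenberg ferromagnet\\
on graphs by finite range decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the classical Heisenberg ferromagnet is magnetized at low
temperature on every bounded degree graph whose heat kernel has dimension
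larger than seven, and on every infinite vertex-transitive graph that is not
quasi-isometric to $\Z$, $\Z^2$ or $\Z^3$. The couplings may be inhomogeneous,
and reflection positivity is not used. A finite range decomposition lets us
shorten a random walk to a path whose skeleton has bounded potential. These
paths carry the boundary condition through the XY model obtained by freezing
one spin component, and the Lee--Yang theorem controls the frozen component.
The same paths give exponential intersection tails on all transient
vertex-transitive graphs. Hence the XY model on a vertex-transitive graph
orders if and only if the graph is transient.
\end{abstract}

\section{Introduction and main result}

\subsection{Gaussian spin waves}

We begin with a magnet that can be solved exactly. Throughout, $G=(V,E)$ is an
infinite connected graph with degrees at most $\Delta$, and $\Lambda\subset V$
is finite. Let $\varphi:V\to\R$ vanish outside $\Lambda$ and have density
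proportional to $\exp(-\frac\beta2\sum_{xy\in E}(\varphi_x-\varphi_y)^2)$. Then
\begin{equation}\label{eq:gauss}
  \E\cos\varphi_o=\exp\bigl(-R_\Lambda(o)/2\beta\bigr),
\end{equation}
where $R_\Lambda(o)$ is the effective resistance between $o$ and
$V\setminus\Lambda$. Thus the planar spins $e^{i\varphi_x}$ remember the
boundary condition as $\Lambda\uparrow V$ exactly when $G$ is transient, and
their magnetization is then $1-O(1/\beta)$.

The $O(N)$ ferromagnet has spins $\sigma_x=(\sigma^1_x,\dots,\sigma^N_x)$ in the
unit sphere of $\R^N$. We fix $\sigma_x=(1,0,\dots,0)$ outside $\Lambda$ and
weight the product of the uniform measures by
\begin{equation}\label{eq:model}
  \exp\Bigl(\beta\sum_{xy\in E,\ \{x,y\}\cap\Lambda\neq\emptyset}
  J_{xy}\,\sigma_x\cdot\sigma_y\Bigr),\qquad 1\le J_{xy}\le\kappa .
\end{equation}
The expectation is denoted by $\la\cdot\ra_\Lambda$. This is the XY model for
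$N=2$ and the classical Heisenberg model for $N=3$.

Formula \eqref{eq:gauss} is the usual low temperature approximation to
$\la\sigma_o^1\ra_\Lambda$. One half of what it predicts is a theorem: a
continuous symmetry is not broken on a recurrent graph \cite{MW}. The other
half needs an assumption on the geometry, since there are transient trees on
which these models never order \cite{PS}.

\subsection{Symmetry breaking on graphs}

It is an old problem to prove that the Heisenberg ferromagnet orders under a
geometric condition on the graph alone. Fr\"ohlich, Simon and Spencer
\cite{FSS} proved order on $\Z^d$, $d\ge3$. Their method needs reflection
positivity, which is lost when the graph or the couplings are slightly changed.
Balaban's renormalization group analysis \cite{Bal} does without it, but is
also written for $\Z^d$. Trees were treated by Pemantle and Steif \cite{PS}.

More is known for smaller symmetry groups. For percolation and the Ising model,
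Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY} established a
phase transition on graphs of dimension larger than four and on
vertex-transitive graphs of superlinear growth. They used a decomposition of
the Gaussian free field into fields of finite range. Easo, Severo and Tassion
\cite{EST} extended this to uniformly transient graphs.

For abelian models on $\Z^d$, proofs of order without reflection positivity
were given in \cite{FS,KK}. Garban and Spencer \cite{GS}, building on
\cite{AMMSS}, gave a short one for the XY model. It applies whenever the graph
carries random infinite paths with \emph{exponential intersection tails}. Such
paths were constructed on $\Z^d$, $d\ge3$, by Benjamini, Pemantle and Peres
\cite{BPP} (see also \cite{HM}) and on the discrete Heisenberg group by
Benjamini and Schramm \cite{BS}. The question whether they exist on every
transient Cayley graph goes back to \cite{BPP}. For $N\ge3$, the method of
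\cite{AMMSS,GS} gives order for disordered models on the Nishimori line. It
does not reach the ferromagnet, because the last step is a correlation
inequality for abelian spins.

Our proof has two parts. The first uses the idea of Bauerschmidt \cite{Bau},
itself related to Carne's formula \cite{Car}: by means of Chebyshev
polynomials, a Green form splits into positive semi-definite pieces, where the
piece describing times of order $L^2$ has range $O(L)$. Suppose that a random
walk gives too much weight to one such piece. This is very unlikely, and by the
finite range the offending part of the walk can be replaced by a shortcut of
length $O(L)$. What remains of the walk then has bounded potential, with
probability one.

The second part is a bootstrap. Given the third spin components, the first two
form an XY model, whose couplings are small where the spins are near the poles.
This description appears in work on the two-dimensional model \cite{PaSe,AGS}.
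If sets of bounded potential are unlikely to lie near the poles, our paths show
that this XY model is ordered, and that an extra spin coupled to such a set is
aligned with the boundary. The Lee--Yang theorem turns this into a large
deviation bound for the second component. By symmetry the bound holds for the
third component, and it is stronger than the one we assumed.

\subsection{Heat kernel and Green forms}

Let $P$ be the transition matrix of the lazy random walk, with
$P(x,y)=1/(2\Delta)$ for neighbours and $P(x,x)=1-\deg(x)/(2\Delta)$. It is
symmetric with spectrum in $[0,1]$. We say that $G$ satisfies \eqref{eq:H} if
there is $A$ such that
\begin{equation}\label{eq:H}\tag{$H_d$}
  P^n(x,x)\le An^{-d/2}\qquad\text{for all $x\in V$, $n\ge1$.}
\end{equation}
We use the Green function $g=g_1=\sum_{n\ge0}P^n$ and its square
$g_2(x,y)=\sum_zg(x,z)g(z,y)$. Then $g\le g_2$ entrywise, and $g_2$ is bounded
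if \eqref{eq:H} holds with $d>4$.

We need the following dichotomy, which combines theorems of Gromov, Trofimov
and Varopoulos; see \cite{Woe,DGRSY}. A vertex-transitive graph either
satisfies \eqref{eq:H} for every $d$, or is quasi-isometric to a finitely
generated torsion-free nilpotent group. It is recurrent exactly when it is
quasi-isometric to $\Z$ or $\Z^2$.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Suppose that $G$ satisfies \eqref{eq:H} with $d>7$, or that $G$ is
vertex-transitive and not quasi-isometric to $\Z$, $\Z^2$ or $\Z^3$. Then there
is $C=C(G,\kappa)$ such that the Heisenberg model \eqref{eq:model} satisfies
\begin{equation}
  \la\sigma^1_o\ra_\Lambda\ge1-C/\beta
  \qquad\text{for all $\beta>0$, all finite $\Lambda$ and all $o\in\Lambda$.}
\end{equation}
\end{theorem}

Constants $c,C>0$ may change from line to line. They never depend on $\beta$,
$\Lambda$, $o$ or the individual couplings.

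\subsection{Examples}

\begin{example}[Lattices]
The theorem applies to $\Z^d$, $d\ge4$, with any finite generating set and any
couplings in $[1,\kappa]$. The couplings need no symmetry or periodicity.
\end{example}

\begin{example}[Groups]
It applies to every Cayley graph of a group that is not finite or virtually
$\Z$, $\Z^2$ or $\Z^3$. This includes the discrete Heisenberg group and all
groups of intermediate or exponential growth.
\end{example}

\begin{example}[Graphs without symmetry]
Suppose that every finite $B\subset V$ has at least $c|B|^{1-1/d}$ boundary
edges. Then \eqref{eq:H} holds \cite{Woe}, so the theorem applies if $d>7$.
\end{example}

\subsection{Remarks}

\begin{remark}
For the XY model we obtain more. In Section~\ref{sec:ext} we show that
exponential intersection tails and long-range order hold under \eqref{eq:H}
with $d>5$, and on every transient vertex-transitive graph.
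\end{remark}

\begin{remark}
Two natural cases are not settled here. The first is $N=3$ on general graphs
quasi-isometric to $\Z^3$. There a long segment has capacity much smaller than
its length, so paths do not have bounded potential. The second is $N\ge4$,
since our proof uses the Lee--Yang theorem for spins in $\R^3$.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Sparse paths and the conditional XY model}

We state four lemmas, deduce the theorem, and then prove the lemmas. The graph
enters only through the first one. An \emph{exit path} from $x\in\Lambda$ is a
self-avoiding path that starts at $x$ and ends at its first vertex outside
$\Lambda$. As a set, it stands for its vertices in $\Lambda$.

\begin{lemma}[Sparse paths]\label{lem:paths}
Under the assumptions of Theorem~\ref{thm:main}, there is $C_0\ge3$ with the
following property. For every $o\in V$ there are a set $V_0\ni o$ and a
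symmetric kernel $q:V_0\times V_0\to[0,C_0]$ such that, for all $b\ge C_0$, all
finite $\Lambda$ and all $x\in\Lambda\cap V_0$, there is a random exit path
$\gamma_x$ from $x$ with a random subset $S_x\subset\gamma_x\cap V_0$ satisfying
\begin{equation}\label{eq:sparse}
  \sum_{y\in S_x}q(z,y)\le C_0\log b\qquad\text{for all $z\in V_0$.}
\end{equation}
Moreover, let $(\gamma_x,S_x)$ and $(\gamma'_y,S'_y)$ be independent, and put
$I=\gamma_x\cap\gamma'_y$, $I_0=S_x\cap S'_y$, $I_1=I\setminus I_0$. Then
\begin{equation}\label{eq:overlap}
  \E\bigl[(1+u)^{|I_0|}\,b^{|I_1|}\bigr]\le1+C_0(u+1/b)\,q(x,y)
  \qquad\text{for $0\le u\le\frac1{C_0\log b}$.}
\end{equation}
\end{lemma}

By an \emph{XY model} we mean angles $\theta_v$ on a finite graph, equal to $0$
at a root vertex, with weight $\exp\sum_{e=vw}K_e\cos(\theta_v-\theta_w)$ and
$K_e\ge0$. Ginibre's inequality \cite{Gin} says that the variables
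$\cos(\theta_v-\theta_w)$ have nonnegative means and covariances. In particular
their means increase with the $K_e$.

Attach to the oriented edges independent angles $\xi_e$ with densities
proportional to $e^{K_e\cos\xi_e}$, changing sign when $e$ is reversed. In terms
of the modified Bessel functions $\mathsf I_n$, their means are
$\lambda_e=\E e^{i\xi_e}=\mathsf I_1(K_e)/\mathsf I_0(K_e)$. From
$\mathsf I_0(K)=\mathsf I_2(K)+2\mathsf I_1(K)/K$ and
$\mathsf I_2\le\mathsf I_1$ we get $1/\lambda_e\le1+2/K_e$. For a self-avoiding
path $\gamma$ along edges with $K_e>0$, put
$\Xi(\gamma)=\prod_{e\in\gamma}e^{i\xi_e}/\lambda_e$. By independence,
\begin{equation}\label{eq:Xi}
  \E\,\Xi(\gamma)=1,\qquad
  0\le\E\,\Xi(\gamma)\overline{\Xi(\gamma')}
  \le\prod_{e\text{ common to }\gamma,\gamma'}(1+2/K_e)^2 .
\end{equation}
The next lemma is the argument of \cite{AMMSS,GS}.

\begin{lemma}\label{lem:XY}
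If $Y$ is a linear combination of the $\Xi(\gamma)$, over paths $\gamma$ from
$v$ to the root, then the XY model satisfies
$1-\la\cos\theta_v\ra\le\E|Y-1|^2$.
\end{lemma}

Now consider the Heisenberg model. For $h\ge0$, let $\P_h$ be the measure with
the additional weight $\exp(h\sum_{x\in\Lambda}\sigma_x^1)$. Write
\begin{equation}
  \sigma_x=(r_x\cos\theta_x,\;r_x\sin\theta_x,\;s_x\bar r_x),\qquad
  r_x\in[0,1],\quad\bar r_x=\sqrt{1-r_x^2},\quad s_x=\pm1 .
\end{equation}
Given $r=(r_x)$, the angles form an XY model with couplings
$\beta J_{xy}r_xr_y$. Its root is $V\setminus\Lambda$, and the field is an edge
with coupling $hr_x$ from $x$ to the root. The signs form an independent Ising
model with couplings $\beta J_{xy}\bar r_x\bar r_y$ and no field.

For nonempty $B\subset\Lambda$, let $\P^B_h$ be the measure obtained by adding a
\emph{probe} angle $\phi$, uniform a priori, with the weight
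\begin{equation}\label{eq:probe}
  \exp\Bigl(\sqrt\beta\sum_{x\in B}(\sigma_x^1\cos\phi+\sigma_x^2\sin\phi)\Bigr).
\end{equation}
Given $r$, the angles $(\theta,\phi)$ again form an XY model, in which the probe
is joined to each $x\in B$ with coupling $\sqrt\beta\,r_x$.

\begin{lemma}\label{lem:mono}
Let $\beta$ be large. Under $\P_h$, the field $r$ can be realized as an
increasing function of independent uniform variables $(U_x)_{x\in\Lambda}$ on
$[0,1]$, in such a way that $U_x\ge1/\beta$ implies $r_x\ge\beta^{-2}$. Moreover,
$\E^B_h\Phi(r)\le\E_h\Phi(r)$ for every bounded decreasing $\Phi$.
\end{lemma}

\begin{lemma}\label{lem:LY}
For $a\ge0$, we have
$\P^B_h(\sin\phi\ge a)\le\exp\bigl(-a^2/(2\,\E^B_h\sin^2\phi)\bigr)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\beta$ is large. Fix $\Lambda$ and $o\in\Lambda$, set
$\delta=1/100$, and apply Lemma~\ref{lem:paths} with $b=\beta^{15}$. Let
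$\W=\{x\in\Lambda:r_x<\delta\}$ be the set of \emph{weak} sites. Call
$B\subset\Lambda\cap V_0$ \emph{sparse} if it satisfies \eqref{eq:sparse} in
place of $S_x$. Subsets of sparse sets are sparse. Define
\begin{equation}
  F(h)=\max\bigl\{\P_h(B\subset\W)^{1/|B|}:\ B\neq\emptyset\text{ sparse}\bigr\}.
\end{equation}
In Steps 1--3 we prove that, for every $h\ge0$,
\begin{equation}\label{eq:boot}
  F(h)\le1/b\quad\Longrightarrow\quad F(h)\le1/(2b).
\end{equation}
So suppose that $F(h)\le1/b$.

\smallskip\noindent\emph{Step 1: a second moment bound.}
Realize $r$ as in Lemma~\ref{lem:mono}, and let $\omega_z=\one\{U_z\ge1/\beta\}$
and $p=1-1/\beta$. Given $U$, sample $\xi$ with the couplings of the conditional
XY model. For $x\in\Lambda\cap V_0$ put
\begin{equation}
  Y_x=\sum_\gamma\P(\gamma_x=\gamma)\;\Xi(\gamma)\prod_{z\in\gamma}\frac{\omega_z}{p},
\end{equation}
where a term is zero if some $\omega_z$ vanishes. If $x$ is joined to a probe,
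define $Y_x^*$ in the same way, with the edge from the probe to $x$ put in front
of $\gamma$. Averaging over $\xi$ and then $U$ gives $\E Y_x=\E Y_x^*=1$. We
claim that, with $\alpha=1+5/(\delta\sqrt\beta)$,
\begin{equation}\label{eq:second}
  \E|Y_o|^2\le1+\frac C\beta,\qquad
  \E\,Y_x^*\overline{Y_y^*}\le\alpha^{\one\{x=y\}}\Bigl(1+\frac C\beta q(x,y)\Bigr).
\end{equation}

Fix the two paths and their subsets, and suppose that $\omega=1$ on both paths.
We bound the product in \eqref{eq:Xi}. The paths share at most $|I|$ edges of
$G$. Such an edge contributes at most $1+5/(\delta^2\beta)$ if it has no weak
endpoint. They share a probe edge only if $x=y$, and it contributes at most
$\alpha$ if $x$ is not weak. At most $2|I\cap\W|$ shared edges have a weak
endpoint. Their couplings are at least $\beta^{-3}$, so each contributes at most
$\beta^7$. Hence the product is at most
\begin{equation}
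  \alpha^{\one\{x=y\}}\bigl(1+5/(\delta^2\beta)\bigr)^{|I|}\,
  \beta^{14|I_1|}\,\beta^{14|I_0\cap\W|}.
\end{equation}
The last factor is decreasing in $U$. The product of the $\omega_z/p$ along both
paths is increasing in $U$ and has mean $p^{-|I|}$. By Harris's inequality, the
mean of the product of these two variables is at most the product of their
means. Since $I_0$ is sparse and $F(h)\le\beta^{-15}$,
\begin{equation}
  \E_h\beta^{14|I_0\cap\W|}\le\sum_{B\subset I_0}\beta^{14|B|}\,\P_h(B\subset\W)
  \le(1+1/\beta)^{|I_0|}.
\end{equation}
Altogether we obtain the bound $\alpha^{\one\{x=y\}}(1+u)^{|I_0|}b^{|I_1|}$ with
$u=6/(\delta^2\beta)$. The factor $\alpha$ is absent for $Y_o$. Averaging over
the paths with \eqref{eq:overlap} proves \eqref{eq:second}.

\smallskip\noindent\emph{Step 2: the probe is aligned.}
Let $B$ be sparse and nonempty, and put $n=\sqrt\beta\,|B|$. The function
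$\Phi(r)=\E^B_h(1-\cos\phi\mid r)$ is decreasing by Ginibre's inequality. We use
Lemma~\ref{lem:mono}, then Lemma~\ref{lem:XY} with
$Y=|B|^{-1}\sum_{x\in B}Y_x^*$ for each value of $U$, and then
\eqref{eq:second}:
\begin{equation}\label{eq:aligned}
  \E^B_h(1-\cos\phi)\le\E_h\Phi(r)\le\E|Y|^2-1
  \le\frac{\alpha-1}{|B|}+\frac{C\log\beta}{\beta|B|}\le\frac6{\delta n}.
\end{equation}

\smallskip\noindent\emph{Step 3: sparse sets are rarely weak.}
By \eqref{eq:aligned}, $\E^B_h\sin^2\phi\le12/(\delta n)$. Lemma~\ref{lem:LY}
with $a=\cos\delta^2$ gives
\begin{equation}\label{eq:tail}
  \P^B_h\bigl(|\phi-\pi/2|\le\delta^2\bigr)\le e^{-\delta n/25}=e^{-4\delta^2n}.
\end{equation}
The density of $\phi$ is proportional to the $\P_h$-expectation $Z(\phi)$ of
\eqref{eq:probe}. Clearly $Z\le e^n$ and $|(\log Z)'|\le n$. So the left side of
\eqref{eq:tail} is at least $\pi^{-1}\delta^2Z(\pi/2)e^{-(1+\delta^2)n}$.
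Exchanging the second and third spin components preserves $\P_h$, and therefore
\begin{equation}
  \E_h\exp\Bigl(\sqrt\beta\sum_{x\in B}\sigma^3_x\Bigr)=Z(\pi/2)
  \le\pi\delta^{-2}e^{(1-3\delta^2)n}.
\end{equation}
At a weak site, $|\sigma^3_x|\ge1-\delta^2$. Given $r$, all signs in $B$ are
positive with probability at least $2^{-|B|}$, because Ising correlations are
nonnegative. By Markov's inequality,
\begin{equation}
  \P_h(B\subset\W)\le2^{|B|}\,\P_h(\sigma^3\ge1-\delta^2\text{ on }B)
  \le2^{|B|}\pi\delta^{-2}e^{-2\delta^2\sqrt\beta|B|}\le(2b)^{-|B|}
\end{equation}
for large $\beta$. This proves \eqref{eq:boot}.

\smallskip\noindent\emph{Step 4: conclusion.}
Since $\Lambda$ is finite, $F$ is continuous and $F(h)\to0$ as $h\to\infty$. By
\eqref{eq:boot}, $F$ takes no value in $(1/(2b),1/b]$. Hence $F(0)\le1/b$.
Step~1 and Lemma~\ref{lem:XY} now give $\la1-\cos\theta_o\ra_\Lambda\le C/\beta$.
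Also, by symmetry,
\begin{equation}
  \la1-r_o\ra_\Lambda\le\la(\sigma_o^3)^2\ra_\Lambda=\la(\sigma_o^2)^2\ra_\Lambda
  \le2\la1-\cos\theta_o\ra_\Lambda .
\end{equation}
The theorem follows from $1-\sigma^1_o\le(1-r_o)+(1-\cos\theta_o)$.
\end{proof}

\subsection{Proof of Lemmas~\ref{lem:XY}--\ref{lem:LY}}

These lemmas are versions of known facts. We prove the forms that we used.

\begin{proof}[Proof of Lemma~\ref{lem:XY}]
Let $\theta^*_v$ be independent uniform angles, equal to $0$ at the root, and
let $y_e=\theta^*_v-\theta^*_w+\xi_e$ for $e=(v,w)$. Given $y$, the law of
$\theta^*$ has weight $\exp\sum_eK_e\cos(\theta^*_v-\theta^*_w-y_e)$. The
inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP} states that, for
any phases $y_e$ and $\psi$, the mean of $\cos(\theta^*_v-\psi)$ under this law
is at most $\la\cos\theta_v\ra$. Thus $M=\E(e^{i\theta_v^*}\mid y)$ satisfies
$|M|\le\la\cos\theta_v\ra$.

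The angles $\theta^*$ telescope along each path, so $e^{i\theta^*_v}Y$ is a
function of $y$. Since conditional expectation minimizes the mean square error,
\[
  \E|Y-1|^2=\E|e^{i\theta^*_v}Y-e^{i\theta^*_v}|^2\ge1-\E|M|^2
  \ge1-\la\cos\theta_v\ra.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mono}]
The monotonicity argument is that of \cite{Dun,KPV,CC}. With respect to a
product measure, $r$ has density proportional to
$Z_{\rm XY}(r)Z_{\rm Is}(\bar r)$, the product of the two conditional partition
functions. For $x\ne y$, the inequalities of Ginibre and Griffiths give
\[
  \partial_{r_x}\partial_{r_y}\log Z_{\rm XY}\ge0,\qquad
  \partial_{\bar r_x}\partial_{\bar r_y}\log Z_{\rm Is}\ge0 .
\]
Each $\bar r_x$ is decreasing in $r_x$, so the density is log-supermodular in
$r$. Consequently the law of $r_x$, given any set of other coordinates, is
stochastically increasing in these coordinates \cite{KR}. Order $\Lambda$, and
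let $r_x$ be the $U_x$-quantile of its law given the earlier coordinates. Then
$r$ is increasing in $U$.

Given all other spins, $\sigma_x^3$ has a density on $[-1,1]$ proportional to
$e^{a\sigma^3_x}\mathsf I_0(a'r_x)$, with $|a|\le\kappa\Delta\beta$ and $a'\ge0$.
As $\mathsf I_0$ is increasing, the probability of $r_x<\beta^{-2}$ is largest
when $a'=0$. In that case $|\sigma_x^3|$ has density at most
$a\coth a\le1+|a|$. The event forces $|\sigma_x^3|>1-\beta^{-4}$, so its
probability is at most $(1+\kappa\Delta\beta)\beta^{-4}<1/\beta$. This gives the
claim about quantiles.

Finally, adding the probe multiplies the density of $r$ by a constant times
$Z^B_{\rm XY}(r)/Z_{\rm XY}(r)$, where $Z^B_{\rm XY}$ includes the probe. By
Ginibre's inequality,
$\partial_{r_x}\log Z^B_{\rm XY}\ge\partial_{r_x}\log Z_{\rm XY}$, so this ratio
is increasing. Harris's inequality for $U$ completes the proof.
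\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:LY}]
We show that $M(z)=\E^B_he^{z\sin\phi}$ has only imaginary zeros. This is the
Lee--Yang theorem for the Heisenberg model \cite{Asa,DN}, in the presence of
transverse fields. It implies the lemma, as observed by Newman \cite{New}.
Indeed, $M$ is even and of exponential type, so Hadamard's theorem then gives
$M(z)=\prod_k(1+z^2/a_k^2)$ with real $a_k$. Hence
$M(z)\le\exp(\frac12z^2\,\E^B_h\sin^2\phi)$ for real $z$, and Markov's
inequality applies.

Let $\operatorname{Re}z>0$, and let $R$ be the reflection of the third
coordinate. Regard the probe as a spin $w$ on the sphere, coupled to $B$ through
$w\cdot\sigma_x$, with the extra weight $e^{\ell\,w\cdot Rw}$. As
$\ell\to\infty$, this weight confines $w$ to the equator. Approximate each
exponential $e^t$ by $(1+t/n)^n$. Then $M$ is a locally uniform limit of
positive multiples of integrals of products of factors of the forms
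\begin{equation}\label{eq:factors}
  1+\varepsilon\,\sigma\cdot\sigma',\qquad1+\varepsilon\,\sigma\cdot R\sigma,\qquad
  1+\varepsilon\sigma^1,\qquad1+\varepsilon z\sigma^2\qquad(0<\varepsilon<1).
\end{equation}

Use the stereographic coordinate $b\in\mathbb C$, with $a=\bar b$:
\[
  \sigma=\frac{(a+b,\;1-ab,\;i(a-b))}{1+ab}.
\]
We claim that no factor in \eqref{eq:factors} vanishes when $a,b,a',b'$ are
instead independent points of the open unit disc $\mathbb D$. First,
\[
  1+\sigma\cdot\sigma'=2\,\frac{\mu(a)}{\mu(a')},\qquad
  \mu(t)=\frac{1+tb'}{1+tb}.
\]
The set $\mu(\mathbb D)$ is convex and omits $0$, so this number is not a
negative real. Hence $(1-\varepsilon)+\varepsilon(1+\sigma\cdot\sigma')\ne0$.
The second factor is the special case $(a',b')=(b,a)$. Next,
\[
  \frac{1-\sigma^1}{1+\sigma^1}=\frac{1-a}{1+a}\cdot\frac{1-b}{1+b},\qquad
  z\sigma^2=z\cdot\frac{1-ab}{1+ab}.
\]
Each is a product of two numbers with positive real part, so neither is a
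negative real. This excludes $\sigma^1=-1/\varepsilon$ and
$z\sigma^2=-1/\varepsilon$, and proves the claim.

The integrand is therefore $Q/\prod_x(1+a_xb_x)^{n_x}$, where $Q$ is a
polynomial of degree at most $n_x$ in each of $a_x$ and $b_x$, without zeros in
the polydisc. For the uniform measure on the sphere,
\[
  \int\frac{\bar b^{\,j}b^k}{(1+|b|^2)^{n}}\,d\sigma
  =\frac{\one\{j=k\}}{(n+1)\binom nj}.
\]
Up to a positive constant, integrating one spin is thus the case $t=1$ of
\begin{equation}\label{eq:contract}
  \sum_{j,k\le n}c_{jk}a^jb^k\ \longmapsto\ \sum_{j\le n}\binom nj^{-1}c_{jj}\,t^j .
\end{equation}
For $|t|<1$, this operation turns a polynomial without zeros in $\mathbb D^2$
into a nonzero number. To see this, replace $a^jb^k$ by
$e_j(a_1,\dots,a_n)e_k(b_1,\dots,b_n)/(\binom nj\binom nk)$, where $e_j$ is the
elementary symmetric polynomial. By the Grace--Walsh--Szeg\H o theorem, the
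result has no zeros in $\mathbb D^{2n}$. Now apply to each pair $(a_i,b_i)$ the
Asano contraction \cite{Asa}: if $c_0+c_1a+c_2b+c_3ab$ has no zeros in
$\mathbb D^2$, then $c_0+c_3t$ has none in $\mathbb D$. The outcome is the right
side of \eqref{eq:contract}.

Apply \eqref{eq:contract} to every spin and let $t\uparrow1$. This exhibits $M$
as a locally uniform limit of functions without zeros in
$\{\operatorname{Re}z>0\}$. By Hurwitz's theorem $M$ has no zeros there, and $M$
is even.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:paths}}

We first treat the assumption \eqref{eq:H}, and then the nilpotent case. The
decomposition that we need is a dyadic variant of the one in \cite{Bau}. Write
$L_j=2^j$.

\begin{lemma}[Finite range decomposition]\label{lem:frd}
Let $k\in\{1,2\}$ and assume \eqref{eq:H} with $d>4$. Then
$g_k=\sum_{j\ge0}C_j$, where the kernels $C_j$ are positive semi-definite and
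vanish for $\dist(x,y)>\rho_j$. Here $\rho_j=KL_j$ with an integer $K=K(d)$, and
\begin{equation}\label{eq:frd}
  |C_j(x,y)|\le CL_j^{2k-d},\qquad
  \sum_yg(x,y)\,|C_j(z,y)|\le CL_j^{2k+2-d}\qquad\text{for all $x,y,z$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $T_n$ be the Chebyshev polynomials. Define $R_0=1$ and
$R_{j+1}=\frac12(1+T_{L_j})R_j$. For $t=\cos\vartheta\in[0,1]$ and
$\varepsilon=1-t=2\sin^2(\vartheta/2)$,
\[
  R_j(t)=\prod_{i<j}\cos^2(L_i\vartheta/2)
  =\Bigl(\frac{\sin(L_j\vartheta/2)}{L_j\sin(\vartheta/2)}\Bigr)^2
  \le\frac3{1+L_j^2\varepsilon}.
\]
Fix an integer $m>d/2$ and put
\[
  W_j=\varepsilon^{-k}\bigl[(1-R_{j+1}^m)^k-(1-R_j^m)^k\bigr].
\]
This is a polynomial in $t$ of degree at most $4mL_j$. It is nonnegative on
$[0,1]$, and $\sum_jW_j=\varepsilon^{-k}$ for $\varepsilon>0$. We have
\[
  R_j^m-R_{j+1}^m\le mR_j^m\sin^2(L_j\vartheta/2)\le\tfrac m2L_j^2\varepsilon R_j^m,
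\]
and summing this gives $1-R^m_{j+1}\le mL_j^2\varepsilon$. Hence
$W_j\le CL_j^{2k}(1+L_j^2\varepsilon)^{-m}$.

Set $C_j=W_j(P)$ and $K=4m$. By \eqref{eq:H}, the spectral measure of $1-P$ at
any vertex gives mass at most $C\varepsilon^{d/2}$ to $[0,\varepsilon]$. The
spectral theorem now yields $g_k=\sum_jC_j$ and
\[
  C_j(z,z)\le CL_j^{2k-d},\qquad\sum_yC_j(z,y)^2\le CL_j^{4k-d}.
\]
Positivity extends the first bound to all entries. For $f=|C_j(z,\cdot)|$,
\[
  gf(x)\le L_j^2\|f\|_\infty+\sum_{n\ge L_j^2}P^{2n}(x,x)^{1/2}\|f\|_2
  \le CL_j^{2k+2-d}.\qedhere
\]
\end{proof}

\begin{lemma}[Paths under \eqref{eq:H}]\label{lem:high}
Let $k\in\{1,2\}$ and assume \eqref{eq:H} with $d>2k+3$. Then the conclusion of
Lemma~\ref{lem:paths} holds with $V_0=V$ and $q=g_2$, except that $q$ is
replaced by $g_k$ in \eqref{eq:sparse}.
\end{lemma}

\begin{proof}
Let $X$ be the lazy walk from $x$. For $f\ge0$ with $\|gf\|_\infty\le1/2$,
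expanding the product and using the Markov property gives Khas'minskii's bound
\begin{equation}\label{eq:khas}
  \E_x\prod_{n\ge0}(1+f(X_n))\le1+2gf(x).
\end{equation}
For any $f\ge0$ we have $f\le\|gf\|_\infty$. So we may apply \eqref{eq:khas} to
$e^{af}-1\le2af$ with $a=1/(4\|gf\|_\infty)$, and obtain
\begin{equation}\label{eq:khas2}
  \P_x\Bigl(\sum_nf(X_n)>t\Bigr)\le2\exp\bigl(-t/(4\|gf\|_\infty)\bigr).
\end{equation}

\smallskip\noindent\emph{Heavy intervals.}
Let $\tau=C_1\log b$, where $C_1$ is a large constant, and let
$\tau_j=\tau L_j^{2k+3-d}$. Then $\sum_j\tau_j\le C\tau$. For times $s<s'$, call
$[s,s']$ \emph{$j$-heavy} if there is a vertex $z$, within distance $\rho_j$ of
both $X_s$ and $X_{s'}$, such that
\[
  \sum_{n=s}^{s'}|C_j(z,X_n)|>\tau_j .
\]
Let $\zeta_j(s)\le\infty$ be the least $s'$ for which this holds. It is a
stopping time. There are at most $e^{CL_j}$ choices of $z$, so \eqref{eq:frd}
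and \eqref{eq:khas2} give
\begin{equation}\label{eq:heavy}
  \P_y(\zeta_j(0)<\infty)\le e^{CL_j-c\tau L_j}\qquad\text{for all $y$.}
\end{equation}

\smallskip\noindent\emph{The skeleton.}
Let $T$ be the exit time from $\Lambda$. Consider sequences
$0=n_0<\dots<n_M=T$ in which every interval $[n_i,n_{i+1}]$ has length one or is
$j$-heavy for some $j$. Choose one with $M$ minimal, by a fixed rule. Its
\emph{skeleton} is $\Sigma=\{X_{n_0},\dots,X_{n_M}\}$.

We claim that $\sum_i|C_j(z,X_{n_i})|\le\tau_j$ for all $z$ and $j$. Otherwise
the sum has at least three nonzero terms, by \eqref{eq:frd} and since $\tau$ is
large. By the finite range, the times of the first and the last of these bound a
$j$-heavy interval. Deleting the $n_i$ between them contradicts minimality.
Summing over $j$, we get
\begin{equation}\label{eq:skel}
  \|g\one_\Sigma\|_\infty\le\|g_k\one_\Sigma\|_\infty\le C\tau .
\end{equation}

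For each interval of the sequence of length at least two, choose $j$ such that
it is $j$-heavy. Join $X_{n_i}$ to $X_{n_{i+1}}$ by a geodesic, which we call a
\emph{$j$-shortcut}. It has length at most $2\rho_j$. The shortcuts and the
remaining steps form a walk from $x$ to $X_T$. Stop it when it first leaves
$\Lambda$ and erase its loops. This defines $\gamma_x$, and we put
$S_x=\gamma_x\cap\Sigma$. Then \eqref{eq:skel} gives \eqref{eq:sparse} for $g_k$.

\smallskip\noindent\emph{Intersections.}
Let primes refer to an independent construction started at $y$. Put
\[
  D_0=\#\{n:X_n\in\Sigma'\},\qquad
  D=\sum_j\ \sum_{j\text{-shortcuts of }X}(2\rho_j+1)\,
  \one\{\dist(X_s,\Sigma')\le4\rho_j\},
\]
where $s$ is the starting time of the shortcut. Define $D'$ like $D$, with the
two walks exchanged. Clearly $|I_0|\le D_0$.

A vertex $v\in I_1$ lies on a shortcut of one of the walks. Among all shortcuts
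through $v$, take one with the largest $j$, say a shortcut of $X$. Then $v$ is
within distance $2\rho_j$ both of its starting point and of $\Sigma'$. Hence
$|I_1|\le D+D'$, and
\begin{equation}\label{eq:amgm}
  (1+u)^{|I_0|}b^{|I_1|}\le\tfrac13\bigl((1+u)^{3D_0}+b^{3D}+b^{3D'}\bigr).
\end{equation}

Condition on the primed walk. If $u\tau$ is small enough, then \eqref{eq:khas}
and \eqref{eq:skel} give
\begin{equation}\label{eq:D0}
  \E_x(1+u)^{3D_0}\le1+Cu\,g\one_{\Sigma'}(x).
\end{equation}
For the second term, let
\[
  f(z)=\sum_jb^{3(2\rho_j+1)}\,\P_z(\zeta_j(0)<\infty)\,
  \one\{\dist(z,\Sigma')\le4\rho_j\}.
\]
Neighbours $z,z'$ satisfy $g(v,z)\le2\Delta\,g(v,z')$. So the sum of $g(v,z)$
over the $4\rho_j$-neighbourhood of $\Sigma'$ is at most
$e^{CL_j}g\one_{\Sigma'}(v)$. By \eqref{eq:heavy}, we can fix $C_1$ so large that
$gf\le b^{-1}g\one_{\Sigma'}$. In particular $\|gf\|_\infty\le1/2$ for large $b$.

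Now $b^{3D}-1$ is at most the sum, over nonempty families of shortcuts counted
by $D$, of the products of their weights $b^{3(2\rho_j+1)}$. Consider such a
family, with starting times $s_1<\dots<s_l$ and scales $j_1,\dots,j_l$. It
satisfies $\zeta_{j_i}(s_i)\le s_{i+1}$ for $i<l$ and $\zeta_{j_l}(s_l)<\infty$.
Sum over all sequences of times and scales with these properties, starting from
the last pair. By the strong Markov property at the times $\zeta_{j_i}(s_i)$,
\begin{equation}\label{eq:D}
  \E_xb^{3D}-1\le\sum_{l\ge1}gf(x)\,\|gf\|_\infty^{l-1}
  \le2b^{-1}g\one_{\Sigma'}(x).
\end{equation}
Finally $\P(z\in\Sigma')\le g(y,z)$, so that $\E\,g\one_{\Sigma'}(x)\le g_2(x,y)$.
Insert \eqref{eq:D0}, \eqref{eq:D} and the corresponding bound for $D'$ into
\eqref{eq:amgm}. This gives \eqref{eq:overlap} if $C_0$ is large enough.
\end{proof}

For nilpotent groups we use oriented paths that are random on all scales, in the
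spirit of \cite{BPP,HM}. Let $\Heis$ be the discrete Heisenberg group, generated
by $\mathsf a,\mathsf b$ with $\mathsf{ba}=\mathsf{abc}$ and $\mathsf c$ central.

\begin{lemma}[Paths in the nilpotent case]\label{lem:nil}
Let $G$ be vertex-transitive and quasi-isometric to a finitely generated group
that contains $\Z^4$ or $\Heis$. Then the conclusion of Lemma~\ref{lem:paths}
holds. If the group only contains $\Z^3$, then it holds without
\eqref{eq:sparse}.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the subgroup. Set $\nu=3$ for $\Z^4$ and $\Heis$, and $\nu=2$ for
$\Z^3$, and let $a=5\nu/6$. We first construct a random sequence
$\mathsf s_1,\mathsf s_2,\dots$ of standard generators, without inverses, such
that $W_n=\mathsf s_1\cdots\mathsf s_n$ satisfies
\begin{equation}\label{eq:unpred}
  \P(W_n=w\mid\mathsf s_1,\dots,\mathsf s_m)\le C(1+n-m)^{-a}
  \qquad\text{for all $m\le n$ and $w\in\Gamma$.}
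\end{equation}

For $i\ge0$, cut the odd multiples of $2^i$ into consecutive blocks of
$M=2^{5i}$ times. The \emph{type} of an assignment of generators to a set of
times is defined as follows. In the abelian case it is the vector of letter
counts. For $\Heis$ it is the number of letters $\mathsf a$, together with the
sum of their times. A block admits at least $cM^\nu$ types. For $\Heis$ this
holds because $l$ letters $\mathsf a$ allow $l(M-l)+1$ different sums. For each
block, fix one assignment of each type and pick one of these uniformly,
independently of the other blocks.

The element $W_n$ determines the type of $\mathsf s_1,\dots,\mathsf s_n$. For
$\Heis$, this is because $W_n=\mathsf a^l\mathsf b^{n-l}\mathsf c^{\sum(p_i-i)}$
when $\mathsf a$ occurs at the times $p_1<\dots<p_l$. If $n-m\ge2^{6i+2}$, then
$(m,n]$ contains a whole block of $2^{5i}$ times. Given all other blocks, at most
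one choice for this block yields $W_n=w$. Taking the largest such $i$ proves
\eqref{eq:unpred}.

Compose the inclusion of $\Gamma$, the quasi-isometry and an automorphism of $G$.
This gives $\iota:\Gamma\to V$ with $\iota(1)=o$, an integer $K$ and a finite set
$Q\subset\Gamma$, the last two independent of $o$, such that
\[
  \dist(\iota(v),\iota(v\mathsf s))\le K\ \text{ for generators }\mathsf s,\qquad
  \dist(\iota(v),\iota(v'))\le2K\ \Longrightarrow\ v'\in vQ .
\]
Let $V_0$ be the $K$-neighbourhood of $\iota(\Gamma)$. For $x\in V_0$, choose
$\hat x\in\Gamma$ with $\dist(x,\iota(\hat x))\le K$. Let $\ell:\Gamma\to\Z$ be
the homomorphism that sends the generators to $1$, and put
\[
  q(x,y)=(1+|\ell(\hat x)-\ell(\hat y)|)^{1-a}.
\]
Join $x,\iota(\hat xW_0),\iota(\hat xW_1),\dots$ by geodesics, stop upon leaving
$\Lambda$, and erase loops. This defines $\gamma_x$. We take $S_x=\gamma_x$, so
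that $I_1=\emptyset$.

Each $z\in\gamma_x$ lies within distance $K$ of some $\iota(\hat xW_n)$, and then
$|\ell(\hat z)-\ell(\hat x)-n|\le C$. So each value of $\ell(\hat z)$ is taken at
most $C$ times on $\gamma_x$. This proves \eqref{eq:sparse} when $a>2$, that is,
when $\nu=3$.

For \eqref{eq:overlap}, we may assume that $\ell_0=\ell(\hat y)-\ell(\hat x)\ge0$.
Condition on $W'$, and call $n$ a \emph{hit} if $\hat xW_n\in\hat yW'_{n'}Q$ for
some $n'$. Then $|I|$ is at most $C$ times the number of hits. Comparing values
of $\ell$ shows that a hit requires $n\ge\ell_0-C$, and that for each $n$ at most
$C$ values of $W_n$ produce one. By \eqref{eq:unpred}, the times $n_1<\dots<n_l$
are all hits with probability at most $\prod_iC(1+n_i-n_{i-1})^{-a}$, where
$n_0=0$. Since $a>1$, for small $u$ we obtain
\[
  \E(1+u)^{|I|}-1\le\sum_{l\ge1}(Cu)^l\sum_{n\ge(\ell_0-C)\vee0}(1+n)^{-a}
  \le Cu\,q(x,y).\qedhere
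\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
Under \eqref{eq:H} with $d>7$, apply Lemma~\ref{lem:high} with $k=2$. Otherwise
$G$ is quasi-isometric to an infinite torsion-free nilpotent group other than
$\Z$, $\Z^2$ and $\Z^3$. If this group is abelian, it contains $\Z^4$. If not,
take a non-central element of its second centre and an element that does not
commute with it. They generate a torsion-free non-abelian quotient of $\Heis$,
which must be $\Heis$ itself. So Lemma~\ref{lem:nil} applies.
\end{proof}

\section{Extensions}\label{sec:ext}

\subsection{Exponential intersection tails}

The bound \eqref{eq:overlap} holds under weaker assumptions than
\eqref{eq:sparse}. By itself it answers the question about intersection tails
recalled in the introduction.

\begin{theorem}\label{thm:eit}
Suppose that $G$ satisfies \eqref{eq:H} with $d>5$, or that $G$ is
vertex-transitive and transient. Then there are $u,C>0$ such that, for every
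$o\in V$, there is a law on infinite self-avoiding paths from $o$ under which two
independent samples satisfy
\begin{equation}\label{eq:eit}
  \E(1+u)^{|\gamma\cap\gamma'|}\le C .
\end{equation}
\end{theorem}

\begin{proof}
By the dichotomy for vertex-transitive graphs, either Lemma~\ref{lem:high} with
$k=1$ or Lemma~\ref{lem:nil} applies. Take $x=y=o$, $b=C_0$ and
$u=1/(C_0\log C_0)$ in \eqref{eq:overlap}. As $b\ge1+u$, we obtain \eqref{eq:eit}
for exit paths, uniformly in $\Lambda$.

Let $\Lambda\uparrow V$ along a sequence for which the law of the first $n$ steps
converges for every $n$. The limit is a law on infinite self-avoiding paths. The
bound holds for their first $n$ steps, and hence for the whole paths by monotone
convergence.
\end{proof}

\subsection{The XY model}

\begin{theorem}\label{thm:xy}
Under the assumptions of Theorem~\ref{thm:eit}, the model \eqref{eq:model} with
$N=2$ satisfies $\la\sigma^1_o\ra_\Lambda\ge1-C/\beta$ for all $\beta>0$, all
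finite $\Lambda$ and all $o\in\Lambda$.
\end{theorem}

\begin{proof}
We may assume that $u'=(1+2/\beta)^2-1$ is at most the constant $u$ in
\eqref{eq:eit}. Stop the paths of Theorem~\ref{thm:eit} when they leave
$\Lambda$, and let $Y$ be the average of $\Xi(\gamma)$ over their law. By
Lemma~\ref{lem:XY}, \eqref{eq:Xi} and the convexity of $t\mapsto(1+t)^n$,
\[
  1-\la\sigma_o^1\ra_\Lambda\le\E(1+u')^{|\gamma\cap\gamma'|}-1
  \le\frac{u'}u\,\E(1+u)^{|\gamma\cap\gamma'|}\le\frac C\beta.\qedhere
\]
\end{proof}

Together with the absence of order on recurrent graphs \cite{MW}, this shows that
the prediction of \eqref{eq:gauss} is correct for the XY model on every
vertex-transitive graph: the model orders at low temperature if and only if the
graph is transient.

\end{document}
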